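\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{deef}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\be}{\mathbf{e}}
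\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\fm}{\mathfrak{m}}

\title[An HKR theorem for Hölder algebras]{A Hochschild-Kostant-Rosenberg theorem\\ for Hölder algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{19D55, 46M20, 26A16, 58B34}

\begin{document}

\begin{abstract}
We compute the reduced Hochschild and cyclic homology of the small Hölder algebra $h^\alpha(M)$ of a closed manifold, in all degrees and for all $0<\alpha<1$. The Hochschild group in degree $m\geq 1$ is a space of rough differential forms of degree $k$, where $k$ is the integer of the same parity as $m$ with $m\alpha<k<(m+1)\alpha$. It vanishes if there is no such integer. For $k<m$ these classes have no counterpart for smooth functions. The computation rests on a description by Alexander-Spanier cochains that holds on every compact doubling metric space. For the full Hölder algebra, we show that all remaining reduced homology is detected by singular cocycles, of which the exotic cocycles of Goffeng and Nest are examples.
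\end{abstract}

\maketitle

\section{Introduction}

The Hochschild homology of the algebra of smooth functions on a closed manifold $M$ is the space of differential forms, and its cyclic homology is assembled from forms and de Rham cohomology. This theorem of Connes \cite{connes}, modelled on that of Hochschild, Kostant and Rosenberg \cite{hkr}, is the starting point of noncommutative differential geometry. The Hölder algebra $C^\alpha(M)$, $0<\alpha<1$, still carries finitely summable Fredholm modules, but its homology is far less understood. Goffeng and Nest \cite{gn} proved that the cyclic homology of $C^\infty(M)$ injects into that of $C^\alpha(M)$ in large degrees. They also used Dixmier traces to construct exotic cocycles, which vanish on the small Hölder algebra $h^\alpha(M)$. Their work leaves open what replaces the differential forms at Hölder regularity, and whether there are further exotic invariants. In this paper we answer both questions for reduced homology, that is, for cycles modulo the closure of the boundaries. This is the part of homology that continuous cocycles can detect.

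The earlier computations that we know of concern degree one or alternating cocycles. Bade, Curtis and Dales \cite{bcd} proved that $h^\alpha$ is weakly amenable for $\alpha<1/2$, and that on the circle this holds exactly for $\alpha\leq 1/2$. Johnson \cite{johnson} extended their work to alternating cocycles of higher degree. In the other direction, the integrals of Young \cite{young} and Züst \cite{zust} give a meaning to $\int a_0\rd a_1\cdots \rd a_m$ when $\alpha>m/(m+1)$. These results suggest that the reduced Hochschild homology of $h^\alpha(M)$ consists of $m$-forms above this threshold and vanishes below it. The second half of that guess is false.

Our main result is Theorem \ref{hkrthm}. Write $h^\gamma\Omega^k(M)$ for the closure of the smooth $k$-forms in the $C^\gamma$-norm. For $m\geq 1$ we prove that
$$HH_m^{\red}(h^\alpha(M))\cong h^{(m+1)\alpha-k}\Omega^k(M)+\rd\, h^{m\alpha-k+1}\Omega^{k-1}(M)$$
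if there is an integer $k\equiv m \pmod 2$ with $m\alpha<k<(m+1)\alpha$, and that the group is zero otherwise. The case $k=m$ is the range of Young and Züst. The cases $k<m$ are new. For instance, $HH_3^{\red}(h^\alpha(S^1))$ is non-zero precisely when $1/4<\alpha<1/3$, and no non-zero class in it is a limit of smooth cycles. For cyclic homology we prove, with $s=(m+1)\alpha$, that
$$HC_m^{\red}(h^\alpha(M))\cong \bigoplus_{\substack{k\equiv m\ (2)\\ s-1<k<s}} \frac{h^{s-k}\Omega^k(M)}{\text{exact forms}}\ \oplus \bigoplus_{\substack{k\equiv m\ (2)\\ k\leq s-1}}H^k_{\rm dR}(M).$$
Both formulas come from Theorem \ref{metricthm}, which describes these groups on an arbitrary compact doubling metric space. For the full Hölder algebra, Theorem \ref{singthm} shows that the reduced homology of $h^\alpha$ embeds in that of $C^\alpha$, and that its image is exactly the common kernel of the singular cocycles. Thus cocycles with the vanishing property of those in \cite{gn} account for all exotic invariants of reduced homology. We do not compute the unreduced groups, and we do not treat $\alpha=1$.

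The proof combines several known devices. We localize at the diagonal following Teleman \cite{teleman}, and glue with a version of the collating formula of \cite[Section 9]{bt}. Projective norms are estimated by averaging, as is customary for tensor algebras \cite{varopoulos}. Alexander-Spanier cochains were brought into cyclic theory by Connes and Moscovici \cite{cm}. Cochains whose coboundary vanishes to high order are the subject of the sewing lemma \cite{gubinelli} and of its higher-dimensional versions \cite{cs,st}. Spaces of rough forms close to ours appear in \cite{bouafia,cs}. The main new step is a comparison of the cyclic complex with such cochains that loses no power of the scale.

\section{Hölder algebras and Alexander-Spanier cochains}

Let $(X,\rd)$ be a compact metric space of diameter at most $1$. We assume that $X$ is doubling, i.e. every ball can be covered by a bounded number of balls of half the radius. Fix $\alpha\in(0,1)$. We write $C^\alpha(X)$ for the Banach algebra of $\alpha$-Hölder functions. The small Hölder algebra $h^\alpha(X)$ is the closure of the Lipschitz functions in $C^\alpha(X)$; see \cite{bcd,weaver}. The letter $A$ denotes either algebra, and $\tilde\otimes$ is the projective tensor product.

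Scales $t,\rho>0$ always range over a bounded set, and $t_j:=2^{-j}$. The constants in $\lesssim$ may depend on $X$, on $\alpha$ and on the degrees involved, but not on scales, subsets or base points.

\subsection{Tensor norms at a given scale}

For a non-empty set $U\subseteq X$ and $\beta\in\{\alpha,1\}$, define the submultiplicative seminorm
$$p^\beta_{U,t}(f):=\sup_U|f|+t^\beta\sup_{x\neq x'\in U}\frac{|f(x)-f(x')|}{\rd(x,x')^\beta}.$$
We use the same symbol for the associated projective seminorms on tensor powers. The exponent is $\beta=\alpha$ unless stated otherwise. The exponent $\beta=1$ is only used for algebraic tensors of Lipschitz functions. All estimates are proved for algebraic tensors, which we regard as functions of several variables, and extend by continuity. The norm of $A^{\tilde\otimes\ell}$ is $p_{X,1}$.

\begin{lem}
\label{diaglem}
Let $B_1,\ldots,B_n$ be subsets of a normed space such that $\|\sum_j\zeta_je_j\|\leq C$ whenever $e_j\in B_j$ and $|\zeta_j|=1$. Let $F_j$ be a convex combination of elementary tensors with $\ell$ factors, all in $B_j$. Then $\sum_jF_j$ has projective norm at most $C^\ell$.
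\end{lem}

\begin{proof}
Write $F_j$ as the expectation of a random tensor $e_{j,1}\otimes\cdots\otimes e_{j,\ell}$. Let $\zeta_j$ be uniformly distributed on the $\ell$-th roots of unity, with all these random variables independent. The expectation of $\zeta_{j_1}\cdots\zeta_{j_\ell}$ is $1$ if all indices agree and $0$ otherwise. Hence $\sum_jF_j=\mathbb{E}\bigotimes_{l=1}^\ell\sum_j\zeta_je_{j,l}$.
\end{proof}

\begin{cor}
\label{diagcor}
\begin{enumerate}
\item Let $(U_i)$ be a finite family of sets of bounded overlap. Let $F_i$ be a convex combination of elementary tensors whose factors $f$ are supported in $U_i$ and satisfy $p^\beta_{X,t}(f)\leq 1$. Then $p^\beta_{X,t}(\sum_iF_i)\lesssim 1$.
\item Let $F_j$ be algebraic tensors of Lipschitz functions with $\ell\geq1$ factors. Suppose that $p^1_{X,t_j}(F_j)\leq \lambda_jt_j^{\alpha\ell}$, where $\lambda_j\to 0$. Then $\sum_jF_j$ converges in $h^\alpha(X)^{\tilde\otimes\ell}$, and
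$$p^\alpha_{X,t_J}\Big(\sum_{j\geq J}F_j\Big)\lesssim t_J^{\alpha\ell}\sup_{j\geq J}\lambda_j.$$
\end{enumerate}
\end{cor}

\begin{proof}
The first item is immediate from Lemma \ref{diaglem}. For the second, suppose that $p^1_{X,t_j}(g_j)\leq t_j^\alpha$. Then $|g_j|\leq t_j^\alpha$ and $|g_j(x)-g_j(x')|\leq t_j^\alpha\min(2,\rd(x,x')/t_j)$. Summing two geometric series gives $p^\alpha_{X,t_J}(\sum_{j=J}^{J'}g_j)\lesssim t_J^\alpha$. Lemma \ref{diaglem} now gives the estimate for finite sums. Convergence follows because $p_{X,1}\leq t_J^{-\alpha\ell}p_{X,t_J}$.
\end{proof}

\subsection{Cochains that are closed to high order}

Let $\cC^k$ be the space of bounded alternating functions on $X^{k+1}$, with $\cC^k=0$ for $k<0$. We equip it with the Alexander-Spanier coboundary $\delta$. A \emph{$t$-simplex} is a tuple of points of diameter at most $t$, and $[\varphi]_t$ denotes the supremum of $|\varphi|$ over the $t$-simplices. We also need the complex $\widehat{\cC}^k:=\cC^k\oplus\cC^{k-1}$, with
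$$\delta(\varphi,\psi):=(\delta\varphi,\varphi-\delta\psi),\qquad [(\varphi,\psi)]_t:=[\varphi]_t+t^\alpha[\psi]_t.$$
In both complexes $[\delta\varphi]_t\lesssim[\varphi]_t$. We call a cochain \emph{$s$-small} if $[\varphi]_t=o(t^s)$ as $t\to0$.

\begin{deef}
Let $\cL$ be $\cC$ or $\widehat\cC$, and let $s\geq\alpha$. We write $Z^k_s(\cL)$ for the Banach space of those $\varphi\in\cL^k$ for which $\delta\varphi$ is $s$-small, with the norm
$$[\varphi]_1+\sup_{0<t\leq1}t^{-s}[\delta\varphi]_t.$$
Let $H^k_s(\cL)$ be its quotient by the closed span of the coboundaries and the $s$-small cochains. We set
$$\cH^k_s(X):=H^k_s(\cC),\qquad \cG^k_s(X):=H^k_s(\widehat\cC).$$
\end{deef}

Subtracting $\delta(\psi,0)$ from $(\varphi,\psi)$ shows that every class in $\cG^k_s(X)$ has a representative $(\varphi,0)$. Such a pair belongs to $Z^k_s(\widehat\cC)$ precisely when $[\varphi]_t=o(t^{s-\alpha})$ and $[\delta\varphi]_t=o(t^s)$.

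\begin{lem}
\label{cutlem}
Let $\varphi\in Z^k_s(\cL)$ and $t\leq 1$. Suppose that $\varphi=\delta\psi+\gamma$ on all $t$-simplices. Then the class of $\varphi$ in $H^k_s(\cL)$ has norm
$$\lesssim t^{-s}[\gamma]_t+\sup_{\rho\leq t}\rho^{-s}[\delta\varphi]_\rho.$$
\end{lem}

\begin{proof}
Let $\theta$ be the indicator function of the $t$-simplices. The cochain $\varphi-\delta\psi-\theta\gamma$ vanishes on $t$-simplices, so $\theta\gamma$ represents the class of $\varphi$. On $t$-simplices we have $\delta(\theta\gamma)=\delta\varphi$. For $t\leq\rho\leq1$ we have $[\delta(\theta\gamma)]_\rho\lesssim[\theta\gamma]_\rho\leq(\rho/t)^\alpha[\gamma]_t\leq(\rho/t)^s[\gamma]_t$.
\end{proof}

\section{Cyclic and Hochschild homology}

We follow the notation of \cite{gn}. Thus $C_m(A)=A^{\tilde\otimes (m+1)}$ carries the Hochschild boundary $b$ and the signed cyclic permutation $\Lambda$, and $C^\lambda_m(A)=C_m(A)/(1-\Lambda)C_m(A)$. To measure an element of $C_m^\lambda(A)$ we use its $\Lambda$-invariant representative. The reduced groups $HH^\red_m(A)$ and $HC^\red_m(A)$ are the Banach spaces $\ker b/\overline{\operatorname{im}b}$ of these two complexes. They are invariant under bounded chain homotopy equivalences.

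We call an operator \emph{universal} if in each degree it is a fixed linear combination of compositions of the following operations: permuting factors, multiplying two factors, and inserting a factor $1$. When a base point $y\in X$ is given, we also allow replacing a factor $a$ by $a(y)1$. Universal operators are uniformly bounded for the seminorms $p^\beta_{U,t}$, provided that $y\in U$.

\subsection{A model for the Hochschild complex}

The following is the chain-level form of Connes' SBI-sequence.

\begin{prop}
\label{coneprop}
There is a chain map $S:C^\lambda_*(A)\to C^\lambda_{*-2}(A)$, built from face maps and cyclic permutations only, such that the complex
$$\widehat C_m(A):=C^\lambda_m(A)\oplus C^\lambda_{m-1}(A),\qquad D(c,w):=(bc,Sc-bw),$$
is homotopy equivalent to $C_*(A)$ through universal operators. The equivalence $\Phi:C_*(A)\to\widehat C_*(A)$ can be chosen to annihilate $a_0\otimes\cdots\otimes a_m$ whenever $a_i=1$ for some $i\geq1$.
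\end{prop}

\begin{proof}
The rows of the cyclic bicomplex, augmented by $C^\lambda_*(A)$, are contracted by polynomials in $\Lambda$ \cite[Section 2.1]{loday}. The augmentation from the total complex to $C_*^\lambda(A)$ is therefore a homotopy equivalence, with inverse and homotopies built from faces and cyclic permutations. Let $S$ be the shift by two columns, transported to $C^\lambda_*(A)$. The shift is degreewise split surjective, so its kernel is homotopy equivalent to $\widehat C_*(A)$. This kernel consists of the Hochschild column and the bar column, and the latter is contracted by inserting $1$. Finally, we precompose with the projection of $C_*(A)$ onto the normalized subcomplex. That projection kills degenerate chains and is homotopic to the identity through faces and degeneracies.
\end{proof}

From now on $(\cK_*(A),D)$ denotes either $(C^\lambda_*(A),b)$, the \emph{cyclic case}, or $(\widehat C_*(A),D)$, the \emph{Hochschild case}. When we compute homology in degree $m$, we assume $m\geq1$ in the Hochschild case. In the two cases we put, respectively,
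$$|c|_{U,t}:=p_{U,t}(c),\qquad |(c,w)|_{U,t}:=p_{U,t}(c)+t^\alpha p_{U,t}(w).$$
The weight $t^\alpha$, which we keep also when $\beta=1$, allows us to treat the two cases together. In both of them
\begin{equation}
\label{normcomp}
\|w\|:=|w|_{X,1}\leq t^{-\alpha(q+1)}|w|_{X,t},\qquad w\in\cK_q(A),\quad t\leq1.
\end{equation}
An operator on $\widehat C_*(A)$ is \emph{triangular} if it preserves the second summand. In the cyclic case the condition is empty. Universal triangular operators, such as $D$, are uniformly bounded for $|\cdot|_{U,t}$ when $U$ contains the base point.

\subsection{Splitting off the constants}

Let $\fm_y\subseteq A$ be the ideal of functions vanishing at $y$, so that $A=\C\oplus\fm_y$.

\begin{prop}
\label{baseprop}
There are universal triangular operators $h_y,e_y,\Pi_y$ on $\cK_*(A)$ with
$$Dh_y+h_yD=1-e_y-\Pi_y.$$
Here $e_y$ is the chain map into $\cK_*(\C)$ induced by evaluation at $y$, and $\Pi_y$ is a chain map into $\cK_*(\fm_y)$. Both $h_y$ and $\Pi_y$ vanish on $\cK_*(\C)$. If $y\in U$, $\diam U\leq2\rho$ and $\rho\leq t$, then
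\begin{equation}
\label{key}
|\Pi_yw|_{U,\rho}\lesssim(\rho/t)^{\alpha(q+1)}|w|_{U,t},\qquad w\in\cK_q(A).
\end{equation}
\end{prop}

\begin{proof}
Call a tensor factor from $\fm_y$ a \emph{letter}. The quotient complex $Q$ of $\cK_*(A)$ by $\cK_*(\C)\oplus\cK_*(\fm_y)$ is the closed span of the cyclic words that contain at least one letter and at least one $1$. Let $D_0$ be the part of the differential of $Q$ that preserves both the summand and the number of letters.

In a gap $1^{\otimes j}$ between two cyclically consecutive letters, $D_0$ deletes a $1$, with coefficient $\pm\sum_{i=0}^j(-1)^i$. The complex $P=\bigoplus_{j\geq0}\C1^{\otimes j}$ of one gap is therefore the sum of $\C$, for $j=0$, and a contractible complex. The part of $(Q,D_0)$ with $r$ letters, in a given summand, consists of the $\Z/r$-coinvariants of $\fm_y^{\tilde\otimes r}\otimes(P^{\otimes r}/\C)$. Averaging a contraction of $P^{\otimes r}/\C$ over $\Z/r$ gives a universal contraction $k_0$ of $(Q,D_0)$.

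The operator $D-D_0$ either lowers the number of letters, or maps the first summand to the second without raising that number. Hence $Dk_0+k_0D$ is unipotent in each degree, and $k_0(Dk_0+k_0D)^{-1}$ contracts $Q$. Extend this contraction by zero on $\cK_*(\C)\oplus\cK_*(\fm_y)$ to obtain $h_y$. Then $1-Dh_y-h_yD$ is a chain map into that direct sum. We let $e_y$ and $\Pi_y$ be its two components. Evaluation at $y$ kills $\cK_*(\fm_y)$ and the range of $h_y$, which identifies $e_y$.

Finally, $\Pi_yw$ is unchanged if $f\mapsto f-f(y)$ is applied to every factor, and
$$p_{U,\rho}(f-f(y))\lesssim(\rho/t)^\alpha p_{U,t}(f).$$
The first summand has $q+1$ factors. The second has $q$ factors, and its weight supplies the missing $(\rho/t)^\alpha$. This proves \eqref{key}.
\end{proof}

\begin{deef}
The \emph{essential seminorm} of $z\in\cK_m(A)$ is
$$\|z\|_\ess:=\limsup_{t\to0}\ t^{-\alpha(m+1)}\sup_{y\in X}|\Pi_yz|_{B(y,t),t}.$$
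\end{deef}

By \eqref{key} we have $\|z\|_\ess\lesssim\|z\|$.

\begin{lem}
\label{esslem}
The essential seminorm vanishes on the following elements.
\begin{enumerate}
\item Boundaries, and chains that come from $\cK_m(h^\alpha(X))$.
\item In the cyclic case, $a_0\otimes\cdots\otimes a_m$ when some $a_i$ lies in $h^\alpha(X)$.
\item In the Hochschild case, $\Phi(a_0\otimes\cdots\otimes a_m)$ when $a_i\in h^\alpha(X)$ for some $i\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $s=\alpha(m+1)$ and $U=B(y,t)$. For $w\in\cK_{m+1}(A)$, the estimate \eqref{key} gives $|\Pi_yDw|_{U,t}=|D\Pi_yw|_{U,t}=O(t^{s+\alpha})$. If $f$ is Lipschitz, then $p_{U,t}(f-f(y))=O(t)$. So for an algebraic tensor $z$ of Lipschitz functions, the proof of \eqref{key} gives $|\Pi_yz|_{U,t}=o(t^s)$. Such tensors are dense in $\cK_m(h^\alpha(X))$, which proves (1).

Write $a_l'=a_l-a_l(y)$. Then $p_{U,t}(a_l')=O(t^\alpha)$, and $p_{U,t}(a_i')=o(t^\alpha)$, uniformly in $y$. Universal operators never increase the number of letters. In the cyclic case $\Pi_y$ therefore kills every tensor with a factor $1$. We may thus replace each $a_l$ by $a_l'$, and (2) follows. In the Hochschild case,
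$$\Phi(a_0\otimes\cdots\otimes a_m)=\Phi(a_0'\otimes\cdots\otimes a_m')+a_0(y)\Phi(1\otimes a_1'\otimes\cdots\otimes a_m').$$
The first term contributes $o(t^s)$. The second has only $m$ letters, so its image under $\Pi_y$ lies in the second summand. It contributes $t^\alpha o(t^{\alpha m})$.
\end{proof}

\section{Approximating the diagonal}

In this section we construct the maps that turn cochains on $X$ into cyclic chains. For $t\leq1$, choose a maximal $t$-separated set $\{y_i\}\subseteq X$. Since $X$ is doubling, the balls $B(y_i,Lt)$ have bounded overlap for each fixed $L$. Normalizing the functions $\max(0,2-\rd(\cdot,y_i)/t)$ gives a partition of unity $(\chi_i)$ with $\chi_i$ supported in $B(y_i,2t)$ and with Lipschitz constants $\lesssim1/t$. Let $\vartheta_{i,L}$ be a $(1/t)$-Lipschitz function with values in $[0,1]$ that equals $1$ on $B(y_i,Lt)$ and vanishes outside $B(y_i,(L+1)t)$. For $w\in\cK_q(A)$ put
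$$\langle w\rangle_t:=\sup_{\diam U\leq t}|w|_{U,t}.$$
All estimates in this section hold both for $\beta=\alpha$ and for $\beta=1$.

\subsection{Cutting off near the diagonal}

\begin{prop}
\label{deltaprop}
There are mutually commuting chain maps $\Delta_t$ on $\cK_*(A)$, and operators $K_t$ of degree one, with the following properties. The constant $L$ depends only on the degree.
\begin{enumerate}
\item $1-\Delta_t=DK_t+K_tD$ and $|K_tw|_{X,t}\lesssim|w|_{X,t}$.
\item $\langle\Delta_tw-w\rangle_t=0$.
\item $|\Delta_tw|_{X,t}\lesssim\langle w\rangle_{Lt}$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $\kappa:=\sum_i\chi_i\otimes\vartheta_{i,3}$. Then $\kappa(x,x')=1$ if $\rd(x,x')\leq t$, and $\kappa(x,x')=0$ if $\rd(x,x')>6t$. By Corollary \ref{diagcor}, $p^\beta_{X,t}(\kappa)\lesssim1$. On tensors with $\ell$ factors, let $\mu$ be multiplication by
$$\kappa(x_0,x_1)\kappa(x_1,x_2)\cdots\kappa(x_{\ell-1},x_0).$$
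It commutes with faces and cyclic permutations, hence with $D$. We define $\Delta_t:=2\mu-\mu^2$. Item (2) holds because $\kappa=1$ on $U\times U$ when $\diam U\leq t$.

For (3), note that
$$\mu F=\mu\sum_i(\chi_i\otimes\vartheta_{i,6\ell+2}\otimes\cdots\otimes\vartheta_{i,6\ell+2})F.$$
With $U_i=B(y_i,(6\ell+4)t)$ we have $p_{X,t}(\vartheta_{i,6\ell+2}f)\lesssim p_{U_i,t}(f)$, and the same holds for $\chi_if$. Corollary \ref{diagcor} gives $p_{X,t}(\mu F)\lesssim\sup_ip_{U_i,t}(F)$, and (3) follows.

For (1), let $\kappa_u=1+u(\kappa-1)$, and let $\mu_u$ be defined from $\kappa_u$ as above. For $F\in C_q(A)$ put
$$(K^0_uF)(x,x_0,\ldots,x_q):=(\kappa(x,x_0)-1)\prod_{l<q}\kappa_u(x_l,x_{l+1})\,F(x_0,\ldots,x_q).$$
Let $b'$ be $b$ without its last face. The first face of $K_u^0F$ vanishes, the middle faces give $-K_u^0b'F$, and the last face can be rotated. Modulo the range of $1-\Lambda$, this gives
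$$(bK^0_u+K^0_ub')F\equiv-(\kappa(x_q,x_0)-1)\prod_{l<q}\kappa_u(x_l,x_{l+1})\,F.$$
Precompose with $\mathsf N=\sum_{i=0}^q\Lambda^i$, which satisfies $b'\mathsf N=\mathsf Nb$. The right-hand side becomes $-\frac{\rd}{\rd u}\mu_uF$. Hence $K:=\int_0^1K_u^0\mathsf N\,\rd u$ descends to $C^\lambda_*(A)$, satisfies $bK+Kb=1-\mu$, and is uniformly bounded for $p_{X,t}$.

In the cyclic case take $K_t=K(1-\mu)$. In the Hochschild case, $K'=K\oplus(-K)$ satisfies $DK'+K'D=1-\mu+E$, where $E(c,w)=(0,(SK-KS)c)$ is a chain map with $E^2=0$. Then $K_t:=K'(1-\mu)-EK'$ is triangular, and $DK_t+K_tD=(1-\mu)^2=1-\Delta_t$.
\end{proof}

\subsection{Collating cochains with values in chains}

Let $\cT_m$ be the space of sequences $\xi=(\xi^p)_{p\geq0}$, where $\xi^p$ is a bounded alternating function $X^{p+1}\to\cK_{m+p}(A)$. It is a complex with differential $\bD=\delta+(-1)^pD$. Let $\iota:\cK_*(A)\to\cT_*$ be the inclusion as constant $0$-cochains. Let $\cM_*\subseteq\cT_*$ be the subcomplex of cochains with values in $\cK_*(\C)$. We put
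$$\langle\xi^p\rangle_t:=\sup_{\diam U\leq t}\ \sup_{\by\in U^{p+1}}|\xi^p(\by)|_{U,t}.$$
Estimates in $\cT_*$ are understood componentwise: each component on the left is bounded by a constant times the sum of a fixed finite number of components on the right.

\begin{prop}
\label{sigmaprop}
There are a chain map $\Sigma_t:\cT_*\to\cK_*(A)$ and an operator $G_t$ of degree one on $\cT_*$ such that $\Sigma_t\iota=1$ and $\iota\Sigma_t-1=\bD G_t+G_t\bD$. For every fixed $L\geq 1$ they satisfy
$$\langle\Sigma_t\xi\rangle_{Lt}+\langle G_t\xi\rangle_{Lt}\lesssim\langle\xi\rangle_{(L+4)t}.$$
\end{prop}

\begin{proof}
Let $\hat\chi_i$ act on tensors with $\ell$ factors as multiplication by $\ell^{-1}\sum_l\chi_i(x_l)$, and put $\chi_i'=D\hat\chi_i-\hat\chi_iD$. Then $\sum_i\hat\chi_i=1$, $\sum_i\chi_i'=0$ and $D\chi_i'=-\chi_i'D$. Define
$$\Sigma_t\xi:=\sum_{p\geq0}\ \sum_{i_0,\ldots,i_p}\hat\chi_{i_0}\chi'_{i_1}\cdots\chi'_{i_p}\,\xi^p(y_{i_0},\ldots,y_{i_p}).$$
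The sum is finite because $\xi$ is alternating, and $\Sigma_t\iota=1$. We have
$$D\hat\chi_{i_0}\chi'_{i_1}\cdots\chi'_{i_p}=\chi'_{i_0}\cdots\chi'_{i_p}+(-1)^p\hat\chi_{i_0}\chi'_{i_1}\cdots\chi'_{i_p}D.$$
In $\Sigma_t\delta\xi$ only the face that omits the first vertex survives, and it produces the first term on the right. So $\Sigma_t$ is a chain map.

For $\bz=(z_0,\ldots,z_q)$ write $\xi^{\bz}(\by)=\xi(\bz,\by)$, and set $(G_t\xi)(\bz):=(-1)^q\Sigma_t\xi^{\bz}$. Let $\bz_r$ be $\bz$ with $z_r$ omitted, with the convention $\xi^\emptyset=\xi$. Then
$$(\bD\xi)^{\bz}=\sum_{r=0}^q(-1)^r\xi^{\bz_r}+(-1)^{q+1}\big(\bD(\xi^{\bz})+\iota\xi(\bz)\big).$$
Applying $(-1)^q\Sigma_t$ and adding $(\bD G_t\xi)(\bz)$ leaves $-\xi(\bz)$, together with $\Sigma_t\xi$ when $q=0$. This is the homotopy formula.

Let $\diam U\leq Lt$. The operators $\hat\chi_i$ and $\chi_i'$ are uniformly bounded for $|\cdot|_{U,t}$, and they have seminorm zero if $\chi_i$ vanishes on $U$. The number of remaining indices is bounded independently of $t$, and the corresponding points $y_i$ lie within $2t$ of $U$. By alternation only boundedly many values of $p$ contribute. This proves the estimate.
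\end{proof}

We now write $\Delta_j,K_j,\Sigma_j,G_j$ for these operators at the scale $t_j$, and define
$$\sigma_j:=\Delta_j\Sigma_j,\qquad\tau_j:=(K_{j+1}\Delta_j-K_j\Delta_{j+1})\Sigma_j+\Delta_{j+1}\Sigma_{j+1}G_j.$$
Propositions \ref{deltaprop} and \ref{sigmaprop} show that $\sigma_j:\cT_*\to\cK_*(A)$ is a chain map, and that
\begin{align}
\sigma_j-\sigma_{j+1}&=D\tau_j+\tau_j\bD,\label{tauid}\\
|\sigma_j\xi|_{X,t_j}+|\tau_j\xi|_{X,t_j}&\lesssim\langle\xi\rangle_{Lt_j},\label{tauest}
\end{align}
where $L$ depends only on the degree. By our convention, \eqref{tauest} includes the statement that in a given degree $\sigma_j$ and $\tau_j$ annihilate the components $\xi^p$ with $p\geq N$, where $N$ does not depend on $j$. If $\xi\in\cM_*$, then $\sigma_j\xi$ and $\tau_j\xi$ are algebraic tensors of Lipschitz functions, and \eqref{tauest} holds with $\beta=1$.

\section{Reduced homology of Hölder algebras on metric spaces}

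\subsection{The small Hölder algebra}

\begin{thm}
\label{metricthm}
Let $X$ be a compact doubling metric space, $0<\alpha<1$ and $s=(m+1)\alpha$. There are isomorphisms of Banach spaces, natural for Lipschitz maps,
\begin{align*}
HC^\red_m(h^\alpha(X))&\cong\bigoplus_{k\equiv m\ (2)}\cH^k_s(X),\qquad m\geq0,\\
HH^\red_m(h^\alpha(X))&\cong\bigoplus_{k\equiv m\ (2)}\cG^k_s(X),\qquad m\geq1.
\end{align*}
In each sum only finitely many terms are non-zero.
\end{thm}

We first relate the right-hand sides to $\cM_*$. The space $C^\lambda_q(\C)$ is one-dimensional for even $q\geq0$ and zero otherwise. For even $q\geq2$, the map $S$ is non-zero on it, since the Hochschild homology of $\C$ vanishes in positive degrees. In the cyclic case, $\cM_*$ is therefore a product over even $q\geq0$ of copies of $\cC$, with $\cC^k$ in degree $q-k$. In the Hochschild case, each pair $\cK_q(\C)\to\cK_{q-1}(\C)$ with even $q\geq2$ contributes, after rescaling, a copy of $\widehat\cC$ with $\widehat\cC^k$ in degree $q-k$. The remaining factor, from $\cK_0(\C)$, lies in degrees $\leq0$. Under these identifications $\bD$ becomes $\delta$, and $\langle\cdot\rangle_t$ is equivalent to $[\cdot]_t$. With $\cL=\cC$ or $\widehat\cC$, we put
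$$\mathcal Z:=\prod_{k\equiv m\ (2)}Z^k_s(\cL)\subseteq\cM_m,\qquad \mathcal Q:=\prod_{k\equiv m\ (2)}H^k_s(\cL),$$
with the product topologies.

Next we construct a map in the direction opposite to $\sigma_j$. Define operators on $\cT_*$ by
$$(h\xi)(y_0,\ldots,y_p):=\frac{(-1)^p}{p+1}\sum_{l=0}^ph_{y_l}\xi(y_0,\ldots,y_p),$$
and define $e$ and $\Pi$ from $e_y$ and $\Pi_y$ by the same average, without the sign. Then
$$\Theta:=1-\bD h-h\bD=e+\Pi+R,\qquad R:=-(\delta h+h\delta).$$
On $\cM_*$ we have $e=1$ and $\Pi=R=0$. Since $R$ raises the cochain degree $p$ by one, $(1-R)^{-1}=\sum_rR^r$ is well defined. We set
$$\be:=e(1-R)^{-1}:\cT_*\to\cM_*,\qquad\partial:=\bD\be-\be\bD,\qquad\eta:=\be\iota.$$
The map $\be$ is the identity on $\cM_*$. It is not a chain map, but the next lemma shows that its defect has exactly the order that we need.

\begin{lem}
\label{defectlem}
Let $\xi\in\cT_q$ and $\rho\leq t$. Then
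$$\langle\be\xi\rangle_t\lesssim\langle\xi\rangle_t,\qquad\langle\partial\xi\rangle_\rho\lesssim(\rho/t)^{\alpha(q+1)}\langle\xi\rangle_t.$$
If $z\in\cK_m(A)$ and $\|z\|_\ess=0$, then $\langle\partial\iota z\rangle_t$ and all $\langle\Pi R^r\iota z\rangle_t$ are $o(t^s)$.
\end{lem}

\begin{proof}
The operators $\delta,D,h,e,\Pi$ are uniformly bounded for $\langle\cdot\rangle_t$, which gives the first estimate. Separating the equation $[\bD,\Theta]=0$ according to cochain degree, we find
$$[\bD,e]=[\delta,e],\qquad[\bD,R]=-[\delta,e]-[\delta,\Pi].$$
Hence
$$\partial=[\delta,e](1-R)^{-1}-\be\big([\delta,e]+[\delta,\Pi]\big)(1-R)^{-1}.$$
The range of $[\delta,e]$ lies in $\cM_*$, where $\be=1$. Therefore
\begin{equation}
\label{defectformula}
\partial=-\be\,[\delta,\Pi]\,(1-R)^{-1}.
\end{equation}
When this formula is applied to $\xi$, the operator $\Pi$ acts on chains of degree at least $q$. We estimate the operators to the right of $\Pi$ at scale $t$, those to its left at scale $\rho$, and $\Pi$ itself by \eqref{key}. This gives the second estimate.

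For the last assertion, $\langle\Pi\iota z\rangle_t=o(t^s)$ by the definition of $\|z\|_\ess$, and $\delta\iota z=0$. For $r\geq1$, the values of $R^r\iota z$ have degree at least $m+1$. By \eqref{key}, both $\langle\Pi R^r\iota z\rangle_t$ and $\langle\Pi\delta R^r\iota z\rangle_t$ are $O(t^{s+\alpha})$. Now use \eqref{defectformula}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{metricthm}]
By Proposition \ref{coneprop}, it suffices to identify the reduced homology of $\cK_*(h^\alpha(X))$ in degree $m$ with $\mathcal Q$. For later use, we allow $A$ to be either algebra in Steps 1 and 3.

\emph{Step 1: the map $\eta$.} Let $z\in\cK_m(A)$ be a cycle with $\|z\|_\ess=0$. By Lemma \ref{esslem}, the last condition is automatic for $A=h^\alpha(X)$. We have $\bD\eta z=\partial\iota z$. Lemma \ref{defectlem} shows that $\eta z\in\mathcal Z$, and that the norm of each of its components is $\lesssim\|z\|$. For $w\in\cK_{m+1}(A)$ we have
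$$\eta Dw=\bD\eta w-\partial\iota w,\qquad\langle\partial\iota w\rangle_t=O(t^{s+\alpha}).$$
So $\eta Dw$ is zero in $\mathcal Q$. Thus $\eta$ induces a continuous map from the reduced homology of $\cK_*(h^\alpha(X))$ to $\mathcal Q$. It is natural for Lipschitz maps because $h_y$ and $e_y$ are universal.

\emph{Step 2: the map $\sigma$.} Let $\varphi\in\mathcal Z$. By \eqref{tauest} with $\beta=1$, we have $|\tau_j\bD\varphi|_{X,t_j}=o(t_j^s)$. Apply Corollary \ref{diagcor} to each summand. The series $v_J:=\sum_{j\geq J}\tau_j\bD\varphi$ converges in $\cK_m(h^\alpha(X))$, and
\begin{equation}
\label{tail}
|v_J|_{X,t_J}=o(t_J^s),\qquad\|v_J\|\to0.
\end{equation}
Define $\sigma\varphi:=\sigma_0\varphi-v_0$. By the same estimates, it depends continuously on finitely many components of $\varphi$. From \eqref{tauid} we get, for every $J$,
\begin{equation}
\label{telescope}
\sigma\varphi=\sigma_J\varphi-v_J+D\sum_{j<J}\tau_j\varphi.
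\end{equation}
Thus $D\sigma\varphi=\sigma_J\bD\varphi-Dv_J$. This tends to zero by \eqref{normcomp}, \eqref{tauest} and \eqref{tail}, so $\sigma\varphi$ is a cycle. If $\varphi=\bD\psi$, then $\sigma\varphi=D\sigma_0\psi$. If $\varphi$ is $s$-small, then $\|\sigma_J\varphi\|\to0$, and \eqref{telescope} exhibits $\sigma\varphi$ as a limit of boundaries. So $\sigma$ induces a continuous map from $\mathcal Q$ to reduced homology.

\emph{Step 3: $\sigma\eta=1$.} Let $z\in\cK_m(A)$ be a cycle with $\|z\|_\ess=0$. Choose $N$ so that every $\sigma_J$ annihilates the components of cochain degree at least $N$ in $\cT_m$. Since $\Theta e=e$,
$$\Theta^N=R^N+\sum_{r<N}eR^r+\sum_{r<N}\Theta^{N-1-r}\Pi R^r.$$
In cochain degrees below $N$ we therefore have $\Theta^N\iota z=\eta z+\varepsilon$, where $\langle\varepsilon\rangle_t=o(t^s)$ by Lemma \ref{defectlem}. The chain map $\Theta^N$ is homotopic to the identity, and so is $\Delta_J$. Modulo boundaries we obtain
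$$z\equiv\Delta_Jz=\sigma_J\iota z\equiv\sigma_J\eta z+\sigma_J\varepsilon\equiv\sigma\eta z+v_J+\sigma_J\varepsilon,$$
where $v_J$ is formed from $\varphi=\eta z$. The last two terms tend to zero in norm by \eqref{tail}, \eqref{tauest} and \eqref{normcomp}. Hence $z-\sigma\eta z$ is a limit of boundaries in $\cK_*(A)$.

\emph{Step 4: $\eta\sigma=1$.} Let $\varphi\in\mathcal Z$ and $t=t_J$. Write $\xi\sim\xi'$ if $\langle\xi-\xi'\rangle_t=0$. This relation is preserved by $\bD$ and by $\be$, and on $\cM_*$ it means equality on $t$-simplices. By Propositions \ref{deltaprop} and \ref{sigmaprop},
$$\iota\sigma_J\varphi\sim\iota\Sigma_J\varphi=\varphi+\bD G_J\varphi+G_J\bD\varphi.$$
Together with \eqref{telescope}, this gives
$$\iota\sigma\varphi\sim\varphi+\bD\Xi+\Gamma,\qquad\Xi:=G_J\varphi+\iota\sum_{j<J}\tau_j\varphi,\quad\Gamma:=G_J\bD\varphi-\iota v_J.$$
Here $\langle\Gamma\rangle_{t_J}=o(t_J^s)$ as $J\to\infty$, by Proposition \ref{sigmaprop} and \eqref{tail}. Applying $\bD$ shows that $\bD\Gamma\sim-\bD\varphi$. Applying $\be$ shows that $\varphi_J:=\eta\sigma\varphi-\varphi+\partial\Xi$ satisfies
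$$\varphi_J\sim\bD\be\Xi+\be\Gamma,\qquad\bD\varphi_J\sim\be\bD\Gamma+\partial\Gamma\sim-\bD\varphi+\partial\Gamma.$$
Since $\Xi\in\cT_{m+1}$, the cochain $\partial\Xi$ is $s$-small by Lemma \ref{defectlem}. So $\varphi_J$ represents the class of $\eta\sigma\varphi-\varphi$, for every $J$. The same lemma gives
$$t^{-s}[\be\Gamma]_t+\sup_{\rho\leq t}\rho^{-s}[\partial\Gamma]_\rho\lesssim t^{-s}\langle\Gamma\rangle_t\to0,$$
and we also have $\sup_{\rho\leq t}\rho^{-s}[\bD\varphi]_\rho\to0$. By Lemma \ref{cutlem}, every component of the class of $\eta\sigma\varphi-\varphi$ has norm zero.

Thus $\eta$ and $\sigma$ induce mutually inverse maps. As $\sigma$ annihilates all but finitely many factors of $\mathcal Q$, those factors are zero.
\end{proof}

\subsection{The full Hölder algebra and singular cocycles}

\begin{deef}
Let $m\geq1$. A continuous Hochschild or cyclic $m$-cocycle $\phi$ on $C^\alpha(X)$ is \emph{singular} if $\phi(a_0,\ldots,a_m)=0$ whenever one of $a_1,\ldots,a_m$ lies in $h^\alpha(X)$.
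\end{deef}

The Dixmier trace cocycles $\mathfrak h_\omega$ and $\mathfrak c_\omega$ on Hölder algebras in \cite[Section 6]{gn} are singular, by the argument of \cite[Proposition 5.4]{gn}.

\begin{thm}
\label{singthm}
Let $X$ be a compact doubling metric space, $0<\alpha<1$ and $m\geq1$. The map
$$HH^\red_m(h^\alpha(X))\to HH^\red_m(C^\alpha(X))$$
is injective and has closed range. A class lies in its range if and only if every singular Hochschild cocycle vanishes on it. The same statements hold for $HC^\red_m$ and singular cyclic cocycles.
\end{thm}

\begin{proof}
Let $z\in\cK_m(h^\alpha(X))$ be a cycle and $w\in\cK_{m+1}(C^\alpha(X))$. By Lemma \ref{esslem}, the cycle $z-Dw$ has essential seminorm zero. By Step 1 above, it has the same image in $\mathcal Q$ as $z$. Hence $\sigma\eta(z-Dw)$ represents the class of $z$ over $h^\alpha(X)$, and its norm is $\lesssim\|z-Dw\|$. This proves that the map is bounded below.

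Singular cocycles clearly vanish on the range. Conversely, let $z\in\cK_m(C^\alpha(X))$ be a cycle. If $\|z\|_\ess=0$, then by Step 3 the class of $z$ is that of $\sigma\eta z$, which is a cycle over $h^\alpha(X)$. If $\|z\|_\ess>0$, the Hahn-Banach theorem gives a functional $\phi$ with $|\phi|\leq\|\cdot\|_\ess$ and $\phi(z)\neq0$. By Lemma \ref{esslem}, $\phi$ is a singular cocycle in the cyclic case, and $\phi\circ\Phi$ is one in the Hochschild case.
\end{proof}

\begin{remark}
The dual of reduced homology is the space of cocycles modulo the weak-$*$ closure of the coboundaries. For this cohomology, Theorem \ref{singthm} says that restriction from $C^\alpha(X)$ to $h^\alpha(X)$ is surjective, and that the singular classes are weak-$*$ dense in its kernel.
\end{remark}

\section{The Hölder algebra on a manifold}

Let $M$ be a closed smooth manifold. For $0<\gamma<1$, let $h^\gamma\Omega^k(M)$ be the closure of the smooth $k$-forms in the $C^\gamma$-norm. Exterior derivatives of non-smooth forms, and exactness, are understood in the sense of currents. A sum of two Banach spaces of currents carries the quotient norm from their direct sum.

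\begin{thm}
\label{hkrthm}
Let $M$ be a closed manifold, $0<\alpha<1$ and $s=(m+1)\alpha$.
\begin{enumerate}
\item Let $m\geq1$. If there is an integer $k\equiv m\pmod2$ with $m\alpha<k<(m+1)\alpha$, then
$$HH_m^{\red}(h^\alpha(M))\cong h^{(m+1)\alpha-k}\Omega^k(M)+\rd\, h^{m\alpha-k+1}\Omega^{k-1}(M).$$
Otherwise $HH_m^{\red}(h^\alpha(M))=0$.
\item For all $m\geq0$,
$$HC_m^{\red}(h^\alpha(M))\cong \bigoplus_{\substack{k\equiv m\ (2)\\ s-1<k<s}} \frac{h^{s-k}\Omega^k(M)}{\text{\rm exact forms}}\ \oplus \bigoplus_{\substack{k\equiv m\ (2)\\ k\leq s-1}}H^k_{\rm dR}(M).$$
\end{enumerate}
\end{thm}

By Theorem \ref{metricthm}, we have to compute $\cH^k_s(M)$ and $\cG^k_s(M)$. We do so with Whitney's maps between cochains and forms \cite{whitney}.

\subsection{Cochains and differential forms}

Embed $M$ in some $\R^d$ with diameter at most $1$, and use the Euclidean distance. It is bi-Lipschitz equivalent to any Riemannian distance. Let $\pi$ be the retraction of a tubular neighbourhood onto $M$. For a continuous form $\omega$ on $M$, let $\tilde\omega$ be $\pi^*\omega$ multiplied by a fixed cutoff function that equals $1$ near $M$. Let $I\omega(\by)$ be the integral of $\tilde\omega$ over the affine simplex with vertices $\by$. For a $k$-form,
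\begin{equation}
\label{Iest}
[I\omega]_t\lesssim t^k\|\omega\|_\infty,\qquad[\delta I\omega]_t\lesssim t^{k+\gamma}\|\omega\|_{C^\gamma}.
\end{equation}
The second estimate follows by subtracting a constant form from $\tilde\omega$. For smooth $\omega$ we have $[\delta I\omega]_t=O(t^{k+1})$, so by density $\delta I\omega$ is $(k+\gamma)$-small for all $\omega\in h^\gamma\Omega^k(M)$. If $\omega$ and $\rd\omega$ are continuous, then $\delta I\omega=I\rd\omega$ on small simplices. This follows from Stokes' theorem after regularizing with the Hodge heat semigroup.

\begin{lem}
\label{whitneylem}
There are linear maps $W_j$ and $V_j$ from $\cC^k$ to smooth forms of degrees $k$ and $k-1$, and maps $E_j:\cC^k\to\cC^{k-1}$, with the following properties. We write $t=t_j$.
\begin{enumerate}
\item $\rd W_j=W_j\delta$ and $W_{j+1}-W_j=\rd V_j+V_j\delta$.
\item For $a=0,1$, we have $\|\nabla^aW_j\varphi\|_\infty\lesssim t^{-k-a}[\varphi]_{4t}$ and $\|\nabla^aV_j\varphi\|_\infty\lesssim t^{1-k-a}[\varphi]_{4t}$.
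\item For large $j$, we have $\varphi=IW_j\varphi+\delta E_j\varphi+E_j\delta\varphi$ on $t$-simplices. Moreover $[E_j\varphi]_t\lesssim[\varphi]_{Lt}$ for a constant $L$.
\item If $\omega$ is smooth, then $W_jI\omega\to\omega$ as currents.
\end{enumerate}
\end{lem}

\begin{proof}
Choose the partition of unity $(\chi_i)$ at scale $t$ to be smooth, with $|\nabla^a\chi_i|\lesssim t^{-a}$, and put
$$W_j\varphi:=\sum_{i_0,\ldots,i_k}\varphi(y_{i_0},\ldots,y_{i_k})\,\chi_{i_0}\rd\chi_{i_1}\wedge\cdots\wedge\rd\chi_{i_k}.$$
To define $V_j$, use the same formula on $M\times[0,1]$ and integrate over $u\in[0,1]$. The partition of unity there consists of $1-u$ times the functions at scale $t_j$ and $u$ times those at scale $t_{j+1}$. This gives (1) and (2).

For a $t$-simplex $\by$ we can write $IW_j\varphi(\by)=\varphi(c(\by))$. Here $c(\by)$ is an oriented chain of bounded $\ell^1$-norm whose vertices lie within $O(t)$ of $\by$. For large $j$, the map $c$ commutes with the boundary operator, and it preserves the augmentation. By induction on the dimension, let $g(\by)$ be the cone from a vertex of $\by$ over the cycle $\by-c(\by)-g(\text{boundary of }\by)$. Then $g$ is a homotopy between $1$ and $c$ with the same bounds. Its transpose, extended by zero to the other simplices, is $E_j$. This proves (3).

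For (4), put $P_j=\sum_i\chi_iy_i:M\to\R^d$. Freezing the coefficients of $\tilde\omega$ and using $\sum_i\rd\chi_i=0$, we get $W_jI\omega=P_j^*\tilde\omega+O(t)$. The maps $P_j$ have bounded derivatives and lie within $2t$ of the inclusion. The linear homotopy therefore writes $P_j^*\tilde\omega-\omega$ as $\rd\beta_j+\gamma_j$, with $\beta_j$ and $\gamma_j$ uniformly $O(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hkrthm}]
Put $r=s-\alpha$. We represent classes in $\cG^k_s(M)$ by pairs $(\varphi,0)$, which we denote by $\varphi$. In both groups $[\delta\varphi]_t=o(t^s)$, and in $\cG_s^k(M)$ we also have $[\varphi]_t=o(t^r)$, with $r>0$. Note that
\begin{equation}
\label{translate}
(\delta\psi+\gamma,0)=\delta(\psi,0)+(\gamma,-\psi).
\end{equation}

We will use the following criterion. Suppose that $W_j\varphi=\rd\beta_j+\gamma_j$, with continuous forms $\beta_j,\gamma_j$ such that $\|\gamma_j\|_\infty=o(t_j^{s-k})$. In the case of $\cG^k_s(M)$, suppose also that $\|\beta_j\|_\infty=o(t_j^{r-k+1})$. Then the class of $\varphi$ is zero. Indeed, on $t_j$-simplices we have
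$$\varphi=\delta(E_j\varphi+I\beta_j)+(E_j\delta\varphi+I\gamma_j),$$
and the claim follows from \eqref{Iest}, \eqref{translate} and Lemma \ref{cutlem}.

\emph{Both groups vanish for $k\geq s$.} For a smooth $k$-form $\omega$, the cochain $I\omega$ defines a class in both groups. Let $\theta_j$ be the indicator function of the $t_j$-simplices. Each $\theta_jI\omega$ represents this class, and $[\theta_jI\omega]_1\lesssim t_j^s$. In both complexes,
$$\rho^{-s}[\delta(\theta_jI\omega)]_\rho\lesssim\begin{cases}t_j^\alpha,&\rho\leq t_j,\\(t_j/\rho)^s,&\rho>t_j.\end{cases}$$
So $\sum_{j<J}\theta_jI\omega$ is bounded in $Z^k_s$, uniformly in $J$. It represents $J$ times the class of $I\omega$, which is therefore zero.

Now let $\varphi$ be arbitrary, and put $\omega_j=W_j\varphi$. For large $j$ and $\rho\leq t_j$ we have
$$[\delta I\omega_j]_\rho\lesssim\rho^{k+1}\,o(t_j^{s-k-1})\leq o(1)\rho^s.$$
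In the case of $\cG^k_s(M)$ we also have $[I\omega_j]_\rho\lesssim\rho^k\,o(t_j^{r-k})\leq o(1)\rho^r$. On $t_j$-simplices, $\varphi-I\omega_j=\delta E_j\varphi+E_j\delta\varphi$. By \eqref{translate} and Lemma \ref{cutlem}, the class of $\varphi-I\omega_j$ tends to zero. Hence the class of $\varphi$ is zero.

\emph{The group $\cH^k_s(M)$ for $k<s$.} Since $\|V_j\delta\varphi\|_\infty=o(t_j^{s-k})$, the series
$$\omega(\varphi):=W_0\varphi+\sum_{j\geq0}V_j\delta\varphi$$
defines a continuous form. By Lemma \ref{whitneylem},
\begin{equation}
\label{omegaeq}
W_j\varphi=\omega(\varphi)+(\text{a smooth exact form})+o(t_j^{s-k})
\end{equation}
uniformly. If $s\geq k+1$, then $\rd\omega(\varphi)=\lim_jW_j\delta\varphi=0$. If $s<k+1$, the series converges in $h^{s-k}\Omega^k(M)$, by Lemma \ref{whitneylem}(2) and the geometric series estimate in the proof of Corollary \ref{diagcor}.

By Hodge theory, the exact currents form a closed subspace. If $\varphi$ is a coboundary or is $s$-small, then \eqref{omegaeq} shows that $\omega(\varphi)$ is exact. We obtain a continuous map from $\cH^k_s(M)$ to $H^k_{\rm dR}(M)$ when $s\geq k+1$, and to $h^{s-k}\Omega^k(M)$ modulo exact forms when $s<k+1$.

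Suppose that $\omega(\varphi)$ is exact. Heat regularization shows that it is a uniform limit of smooth exact forms. By \eqref{omegaeq} the criterion applies, so the map is injective. For surjectivity, let $\omega'$ be smooth and closed if $s\geq k+1$, and let $\omega'\in h^{s-k}\Omega^k(M)$ if $s<k+1$. Then $I\omega'\in Z^k_s(\cC)$, and it depends continuously on $\omega'$. The difference $\omega(I\omega')-\omega'$ is exact. For smooth $\omega'$ this follows from \eqref{omegaeq} and Lemma \ref{whitneylem}(4), and in general it follows by density. By the open mapping theorem, our map is an isomorphism.

\emph{The group $\cG^k_s(M)$ for $k<s$.} Now $k-1<r$. We have $\|V_j\delta\varphi\|_\infty=o(t_j^{s-k})$ and $\|V_j\varphi\|_\infty=o(t_j^{r-k+1})$, and both exponents are positive. So the limit
$$\omega(\varphi):=\lim_jW_j\varphi=W_0\varphi+\sum_{j\geq0}V_j\delta\varphi+\rd\sum_{j\geq0}V_j\varphi$$
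exists as a current. If $\omega(\varphi)=0$, the criterion applies with $\beta_j=-\sum_{i\geq j}V_i\varphi$ and $\gamma_j=-\sum_{i\geq j}V_i\delta\varphi$, and the class of $\varphi$ is zero. For $k\leq r$ this always happens, because $\|W_j\varphi\|_\infty=o(t_j^{r-k})$.

Let $r<k<s$. Then $s-k$ and $r-k+1$ lie in $(0,1)$, and the two series converge in the corresponding small Hölder spaces. Thus $(\varphi,\psi)\mapsto\omega(\varphi-\delta\psi)$ is a continuous map
$$Z^k_s(\widehat\cC)\to h^{s-k}\Omega^k(M)+\rd\,h^{r-k+1}\Omega^{k-1}(M).$$
It vanishes on coboundaries. It also vanishes on $s$-small pairs, since for these $W_j\varphi$ and $W_j\psi$ tend to zero uniformly. The induced map on $\cG^k_s(M)$ is injective by the previous paragraph.

Finally, let $\omega'\in h^{s-k}\Omega^k(M)$ and $\omega''\in h^{r-k+1}\Omega^{k-1}(M)$. By \eqref{Iest} and the remarks following it, $(I\omega'+\delta I\omega'',0)$ lies in $Z^k_s(\widehat\cC)$ and depends continuously on $(\omega',\omega'')$. Its image is $\omega'+\rd\omega''$, by Lemma \ref{whitneylem}(4) for smooth forms and by density in general. So the induced map is an isomorphism.

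The interval $(r,s)$ has length $\alpha<1$, so it contains at most one integer. The theorem now follows from Theorem \ref{metricthm}.
\end{proof}

\subsection{Maps induced from $C^\beta\hookrightarrow C^\alpha$}

\begin{cor}
\label{inclcor}
Let $M$ be a closed manifold, $0<\alpha<\beta<1$ and $m\geq1$. Suppose that $\alpha\leq j/m<\beta$ for an integer $j$, or that $m=1$ and $\alpha\leq1/2$. Then the map $HH^\red_m(C^\beta(M))\to HH^\red_m(C^\alpha(M))$ is zero.
\end{cor}

\begin{proof}
The map factors through $HH^\red_m(h^{\gamma}(M))$, where $\gamma=j/m$ in the first case and $\gamma=\alpha$ in the second. In neither case does $(m\gamma,(m+1)\gamma)$ contain an integer.
\end{proof}

For $m=1$ this contains the vanishing for $\beta>2\alpha$ that is obtained conditionally in \cite[Remark 4.5]{gn}. Theorem \ref{hkrthm} also gives $HC^\red_1(h^\alpha(S^1))=0$ for $\alpha\leq1/2$. In particular $[z\otimes z^{-1}]=0$ in $HC^\red_1(C^\alpha(S^1))$ for such $\alpha$, as predicted by \cite[Conjecture 4.7]{gn}. These consequences in degree one can also be extracted, for $\alpha<1/2$, from the weak amenability theorem of \cite{bcd}.

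\subsection{Examples of non-classical homology}

Suppose that $k<m$ in Theorem \ref{hkrthm}(1). Then $\alpha<k/m<1$, and $HH_m^\red(h^{k/m}(M))=0$. So every smooth Hochschild cycle is zero in $HH^\red_m(h^\alpha(M))$, although this group is infinite-dimensional when $k\leq\dim M$. By Theorem \ref{singthm}, its non-zero classes remain non-zero over $C^\alpha(M)$, and no singular cocycle detects them. On the circle the pattern is as follows.

\begin{cor}
Let $m\geq1$. The group $HH^\red_m(h^\alpha(S^1))$ is non-zero if and only if $m$ is odd and $\frac1{m+1}<\alpha<\frac1m$.
\end{cor}

In general, the reduced Hochschild homology of $h^\alpha(M)$ vanishes in positive degrees $m\geq\dim M/\alpha$. This bound is the Hausdorff dimension of $M$ in the metric $\rd^\alpha$.

The lowest summand in cyclic homology has an explicit description. The component of $\eta z$ in cochain degree zero is $y\mapsto e_yz$. So for even $m$ with $(m+1)\alpha<1$, the product map $a_0\otimes\cdots\otimes a_m\mapsto a_0\cdots a_m$ induces an isomorphism
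$$HC^\red_m(h^\alpha(M))\cong h^{(m+1)\alpha}(M).$$

\end{document}
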